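\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}

\title{\bf Power-law fluctuations of infection times for the contact process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the contact process on $\Z^d$, infected sites recover at rate $1$ and
infect each of their neighbours at rate $\lambda$. For every $d\geq2$ and
every supercritical $\lambda$, we show that the time taken by the infection
to reach a set at distance $n$ from its source fluctuates by at least a
power of $n$. There is a constant $\chi>0$ such that this time falls in any
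given unit interval with probability $O(n^{-\chi})$, so that its variance,
given survival, is at least of order $n^{2\chi}$. We also give a one-sided
Harnack inequality for the law of the infection time. The proofs use a
general result saying that a random path with polynomially many possible
positions can be altered in polynomially many places at bounded total cost
in likelihood.
\end{abstract}

\section{Introduction}

The contact process of Harris \cite{Har} is the basic lattice model for an
epidemic in which recovery confers no immunity; see Liggett \cite{Lig} for
a general account. Each site of $\Z^d$ is healthy or infected. An infected
site recovers at rate $1$, and passes the infection to each neighbour at
rate $\lambda$. If $\lambda$ exceeds a critical value $\lambda_c$, an
epidemic started from one site has a positive chance of lasting for ever,
in which case it invades the lattice behind a front moving at constant
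speed.

The first-order behaviour of the front is well understood. A shape theorem
was proved for large $\lambda$ by Durrett and Griffeath \cite{DG}, and holds
for all $\lambda>\lambda_c$ by the work of Bezuidenhout and Grimmett
\cite{BG} (see \cite{Dur}). Garet and Marchand \cite{GM1,GM2} extended it to
random environments and proved large deviation bounds. For $d=1$ the edge
of the infected set satisfies a central limit theorem (Galves and Presutti
\cite{GP}, Kuczek \cite{Kuc}).

For $d\geq2$ the front is a growing interface of dimension $d-1$, to which
the scaling theory of Kardar, Parisi and Zhang \cite{KPZ} is expected to
apply (see \cite{BS}). If $T(x)$ denotes the time at which the site $x$ is
first infected, the prediction is that, given survival,
\begin{equation}\label{scaling}
{\rm Var}[T(x)]\approx|x|^{2\beta},
\end{equation}
with $\beta=1/3$ for $d=2$. In high dimensions even the positivity of
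$\beta$ has been disputed. Some approximate theories have $\beta$ vanishing
above a finite critical dimension \cite{CM}, while simulations suggest
otherwise \cite{MPPR}. We know of no earlier proof, for any $d\geq2$, that
the fluctuations of $T(x)$ are unbounded.

The closest rigorous work concerns first passage percolation, where there
are no recoveries. In the plane, logarithmic lower bounds on the variance
are due to Pemantle and Peres \cite{PP} and to Newman and Piza \cite{NP},
who also obtained a power law in directions where the limit shape is
curved. Fluctuations of order at least $(\log|x|)^{1/2}$ were established
for wide classes of planar models in \cite{Cha,DHHX,BC}, and Elboim
\cite{Elb} bounded the probability of a unit interval by
$C(\log|x|)^{-1/2}$. These arguments depend on the divergence of
$\sum_r r^{1-d}$ and give no growth for $d\geq3$. For recent upper bounds
in rotationally invariant models, see \cite{BSS,AB}. Recoveries bring two
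further difficulties. The randomness fills a region of space-time rather
than of space, so that the analogous sum converges even when $d=2$. Also,
an infection path cannot be hastened by altering a few weights, since a
path which reaches a site earlier meets different recoveries from then on.

In this paper we prove that infection times fluctuate by at least a power
of the distance, in every dimension and direction and throughout the
supercritical phase. No assumption is made about the limit shape. In
particular, if (\ref{scaling}) holds then $\beta>0$ for all $d$. The
exponent we obtain is very small, and we have nothing to say about the true
value of $\beta$.

The plan is to cut many short time intervals out of the history of the
process, rejoining the path of infection across each cut. Each such
operation is costly in likelihood, but we show that the cost is recovered
when the places of the cuts are randomized over many scales. Several
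ingredients are adapted from elsewhere. Lower bounds on fluctuations by an
inexpensive change of measure are the subject of \cite{Cha,Elb}, and local
resampling along an optimal path goes back to van den Berg and Kesten
\cite{BK}. The observation that a monotone entropy has small increments on
most scales is used, for example, in \cite{BDKY,Tao}. It is through this
entropy that the polynomial growth of $\Z^d$ enters. Some such input is to
be expected, since passage times can be tight on trees and other graphs of
exponential growth \cite{DH,BZ}.

\section{The contact process}\label{seccp}

Fix $d\geq2$ and $\lambda>0$, and write $|x|$ for the $\ell_1$ norm of
$x\in\Z^d$. We use the graphical representation. Each site carries a
Poisson process of {\em recoveries} of rate $1$, and each ordered pair of
neighbours carries a Poisson process of {\em arrows} of rate $\lambda$, all
independent. We refer to recoveries and arrows together as {\em marks}. A
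{\em path} moves forward in time, may jump along arrows, and may not pass
through a recovery. Write $(x,s)\to(y,t)$ if there is a path from $(x,s)$
to $(y,t)$. For $S\subset\Z^d$ set
$$
\xi_t^S:=\{y:(x,0)\to(y,t)\mbox{ for some }x\in S\},\qquad
\xi_t:=\xi_t^{\{0\}} .
$$
Let $\tau:=\inf\{t:\xi_t=\emptyset\}$ and $\rho:=P[\tau=\infty]$. We assume
throughout that $\lambda>\lambda_c$, so that $\rho>0$.

The process is self-dual: for fixed $(y,t)$, the sets
$\{x:(x,t-s)\to(y,t)\}$, $0\leq s\leq t$, form a contact process started
from $y$. In particular $P[y\in\xi_t^{\Z^d}]\geq\rho$. Apart from this and
the Harris--FKG inequality, we need two standard estimates. For every
$\lambda>\lambda_c$ there are constants $C_0,c_0>0$ and $\eta\in(0,1]$ such
that for all $t\geq0$,
\begin{align}
P[t<\tau<\infty]&\leq C_0e^{-c_0t};\label{est1}\\
P[\tau=\infty,\ y\in\xi_t^{\Z^d}\setminus\xi_t]&\leq C_0e^{-c_0t}
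\quad\mbox{whenever }|y|\leq\eta t.\label{est2}
\end{align}
These are among the estimates behind the shape theorem. They were proved
for large $\lambda$ in \cite{DG}, and hold for all $\lambda>\lambda_c$ by
the construction of \cite{BG}; see \cite{Dur,GM1} and, for (\ref{est1}),
Theorem I.2.30 of \cite{Lig}.

For non-empty $K\subset\Z^d$, define the {\em infection time}
$$
T(K):=\inf\{t\geq0:\xi_t\cap K\neq\emptyset\},
$$
and put ${\rm dist}(0,K):=\min_{x\in K}|x|$. For example, $K$ could be a
single site, a half-space, or the complement of a ball. Our main result is
as follows.

\begin{theo}\label{thmain}
Let $d\geq2$ and $\lambda>\lambda_c$. There are positive constants
$\chi,C,c$, depending only on $d$ and $\lambda$, such that for every $K$
with $n:={\rm dist}(0,K)\geq1$,
\begin{equation}\label{smallball}
\sup_{b\in\R}P[b\leq T(K)\leq b+1]\leq Cn^{-\chi}.
\end{equation}
Consequently, for $n\geq C$,
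\begin{equation}\label{varbd}
{\rm Var}[T(K)\mid\tau=\infty]\geq c\,n^{2\chi}.
\end{equation}
\end{theo}

By (\ref{smallball}), every deterministic interval of length $o(n^\chi)$
contains $T(K)$ with probability tending to zero. Thus (\ref{varbd})
reflects the typical behaviour of $T(K)$ and is not due to rare events.

We deduce Theorem \ref{thmain} from the next result, a one-sided Harnack
inequality. It says that the infection can be made to arrive early, by any
prescribed amount between $\log n$ and $n^\chi$, at the loss of only a
constant factor in probability.

\begin{theo}\label{thharnack}
Let $d\geq2$ and $\lambda>\lambda_c$. There are positive constants
$\eps_0=\eps_0(d)$, $\chi=\chi(d,\lambda)$ and $n_0=n_0(d,\lambda)$ with
the following property. Suppose that $n:={\rm dist}(0,K)\geq n_0$, and that
$A\subset\R$ is a Borel set with $P[T(K)\in A]\geq n^{-\chi}$. Then
\begin{equation}\label{harnack}
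P[T(K)+h\in A]\geq\eps_0\,P[T(K)\in A]\qquad
\mbox{for all }h\in[\log n,n^{\chi}].
\end{equation}
\end{theo}

\section{Random routes}\label{secroute}

The proof of Theorem \ref{thharnack} rests on a result which does not
involve the contact process. Let $(\Omega,\mu)$ be a standard Borel
probability space and $V$ a countable set. Under $P$, let
$\omega=(\omega_1,\omega_2,\ldots)$ have independent coordinates with law
$\mu$, which we call {\em slabs}. A {\em route} of length $N$ is a sequence
$\gamma_1,\ldots,\gamma_N$ of $V$-valued measurable functions of $\omega$.
Let $B$ be an event, put $Q:=P[\,\cdot\mid B]$, and assume for some
$D\geq1$ that
\begin{enumerate}
\item[(A1)] $P[B]\geq N^{-D}$, and on $B$ all the $\gamma_t$ lie in a
deterministic set with at most $N^D$ elements;
\item[(A2)] on $B$, for each $t\leq N$, the sequence
$(\gamma_1,\ldots,\gamma_{t-1})$ is a measurable function of $\gamma_t$
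and $(\omega_1,\ldots,\omega_t)$.
\end{enumerate}
Condition (A2) is typical of optimal paths. Note that $\gamma_t$ itself may
depend on all of the slabs.

For $t\leq N$ and $t\leq s\leq\infty$, define the {\em word}
$$
O_{t,s}:=(\gamma_1,\ldots,\gamma_t;\ \omega_1,\ldots,\omega_s),
$$
where a list is empty if its last index is not positive. On each space
$V^t\times\Omega^s$, let $\Lambda$ denote the product of counting measure
and $\mu^{\otimes s}$. Under $Q$, the word $O_{t,s}$ has density
\begin{equation}\label{qdef}
q_{t,s}(\pi;\omega_1,\ldots,\omega_s)=
\frac{P[B\cap\{(\gamma_1,\ldots,\gamma_t)=\pi\}\mid
\omega_1,\ldots,\omega_s]}{P[B]}
\end{equation}
with respect to $\Lambda$. When no argument is shown, $q_{t,s}$ stands for
the random variable $q_{t,s}(O_{t,s})$. In particular
$q_{N,\infty}=1/P[B]$, $Q$-almost surely.

A {\em shortening} of an integer interval $(a,b]\subset(0,N]$ is a rule
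which selects an integer $\ell\geq0$ with $2^\ell<b-a$, called its
{\em order}, and replaces the pairs $(\gamma_t,\omega_t)$, $a<t\leq b$, by a
sequence of $b-a-2^\ell$ elements of $V\times\Omega$. The order and the
replacement must be measurable functions of $O_{b,b}$ and an auxiliary
random variable $U$, independent of $\omega$. For $b\leq t\leq s$, let
$O'_{t,s}\in V^{t-2^\ell}\times\Omega^{s-2^\ell}$ be the word obtained from
$O_{t,s}$ by this replacement.

A $(-\infty,\infty]$-valued function $\kappa$ of $(O_{t,s},U)$ is called a
{\em price at $(t,s)$} for the shortening if, for every $j\geq0$ and every
measurable $f\geq0$ on $V^{t-2^j}\times\Omega^{s-2^j}$,
\begin{equation}\label{price}
E_Q\left[\frac{e^{-\kappa}f(O'_{t,s})}{q_{t,s}}\,;\ \ell=j\right]
\leq\int f\,d\Lambda .
\end{equation}
By a {\em price} we mean a price at $(b,b)$. One may think of $\kappa$ as
the net amount of information needed to undo the shortening, in which case
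(\ref{price}) is a form of Kraft's inequality for code lengths \cite{CT}.

Suppose that $N$ is a multiple of $3$, and call the intervals
$(3i-3,3i]\subset(0,N]$ {\em cells}. Suppose that each cell is given an
{\em elementary shortening}, of order $0$ and with a finite non-negative
price, the auxiliary variables for different cells being independent. For a
set $\X$ of cells, let $O^{\X}$ be the word obtained from $O_{N,\infty}$ by
making the replacements for all cells in $\X$. Each replacement is computed
from the original word.

\begin{theo}\label{throute}
For each $D\geq1$ there exist an integer $L\geq2$ and $\eps\in(0,1)$ with
the following property. Let $N=3L^R$ for an integer $R\geq1$. Assume
{\rm(A1)} and {\rm(A2)}, and assume that the $Q$-expected price of the
elementary shortenings, averaged over the cells, is at most $R$. Then for
each integer $J\in[0,\eps R]$ there exist, on an extension of the
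probability space, random sets of cells $\X\subset\Y$ and an event $G$ such
that

{\rm(i)} $\Y$ is independent of $\omega$, and $|\Y|\leq L^{LJ}$;

{\rm(ii)} $Q[G]\geq\eps$, and $|\X|=2^J$ on $G$;

{\rm(iii)} for every measurable $f\geq0$ on $V^{N-2^J}\times\Omega^\infty$,
$$
E_Q[f(O^{\X});G]\leq\frac{1}{\eps P[B]}\int f\,d\Lambda .
$$
\end{theo}

Thus if one alteration has a price which is a small multiple of $\log N$,
then a small power of $N$ of them can be made at a bounded price. Theorem
\ref{throute} is proved in Section \ref{secpfroute}.

\section{Proofs for the contact process}\label{secpfcp}

Throughout this section $n={\rm dist}(0,K)$ is large, and $T:=T(K)$. Take
$D:=3(d+1)$, and let $L$ and $\eps$ be as in Theorem \ref{throute}. Let $R$
be the largest integer such that $N:=3L^R\leq n^{1/2}$. For large $n$,
\begin{equation}\label{NR}
N\geq n^{1/3},\qquad R\geq\frac{\log n}{4\log L},\qquad
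4N\log n\leq\frac n2 .
\end{equation}
Let $c_1\in(0,1)$ be a small constant, to be fixed after Lemma
\ref{lemlink}, and let $z\in[c_1\log n,2c_1\log n]$. All estimates will be
uniform in $z$ and $K$.

The slab $\omega_i$ consists of the marks in the time interval
$((i-1)z,iz]$, translated to $(0,z]$. It determines the map
$$
\Phi_i(S):=\{y:(x,(i-1)z)\to(y,iz)\mbox{ for some }x\in S\},
$$
and we write $\Phi_i(x)$ for $\Phi_i(\{x\})$. Almost surely, $\Phi_i$ maps
finite sets to finite sets. For $v\in\Z^d$ let
$$
\theta(v):=\inf\{t\geq0:(v,Nz)\to(y,Nz+t)\mbox{ for some }y\in K\},
$$
which is a function of $\omega_{N+1},\omega_{N+2},\ldots$

Fix an enumeration of $\Z^d$; the word `first', applied to sites, refers to
it. If $\xi_{Nz}\neq\emptyset$, define the {\em route of $\omega$ with
horizon $N$} backwards in time. Let $\gamma_N$ be the first minimizer of
$\theta$ on $\xi_{Nz}$, and let $\gamma_{t-1}$ be the first
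$x\in\xi_{(t-1)z}$ with $\gamma_t\in\Phi_t(x)$. Then $\gamma_0=0$, and (A2)
holds on $\{\xi_{Nz}\neq\emptyset\}$. If $\xi_{Nz}=\emptyset$, put
$\gamma_t:=0$ for all $t$.

A {\em chain} is a sequence of arrows with increasing times, each starting
at the site where the previous one ends. By counting such sequences, the
probability that a time interval of length $t$ contains a chain of $k$
arrows starting from a given site is at most
\begin{equation}\label{chain}
(2d\lambda t)^k/k!\leq(2ed\lambda t/k)^k .
\end{equation}
Let $F$ be the event that none of the first $N$ slabs contains a chain of
$\log n$ or more arrows starting within distance $n$ of the origin. By
(\ref{chain}), provided $c_1$ is small enough, as we now assume,
\begin{equation}\label{Fbd}
P[F^c]\leq n^{-2d-2}.
\end{equation}

Our first lemma shows that deleting a slab is unlikely to help the
infection to reach a preferred site. A union bound over sites would not be
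enough for this, because $z$ is only a small multiple of $\log n$.

\begin{lemm}\label{lemdelete}
There is a constant $c_2=c_2(d,\lambda,c_1)\in(0,1)$ such that the
following holds for large $n$. Let $S\subset\{x:|x|\leq n/2\}$, let $\prec$
be any total order on $\Z^d$, and put
$$
S^+:=\Phi_3\Phi_2\Phi_1(S)\cup\Phi_3\Phi_1(S).
$$
The probability that $S^+$ is non-empty and its $\prec$-least element is
not in $\Phi_3\Phi_2\Phi_1(S)$ is at most $n^{-c_2}$.
\end{lemm}
{\em Proof.}
Put $s:=\delta z$ with $\delta\in(0,1)$. Let $F_1$ be the event that
neither $[z-s,z]$ nor $[2z,2z+s]$ contains a chain of $\eta z/2$ or more
arrows starting within distance $n$ of the origin. By (\ref{chain}),
$$
P[F_1^c]\leq2(2n+1)^d(4ed\lambda\delta/\eta)^{\eta z/2}\leq1/n,
$$
once $\delta=\delta(d,\lambda,c_1)$ is fixed small enough.

For $|x|\leq3n/4$ define the box
$$
\Gamma_x:=\{y:|y-x|\leq4\log n\}\times[z-s,2z+s].
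$$
The marks of $\Gamma_x$ are the recoveries in it and the arrows with both
ends in it. For sites $u,w$ within distance $\eta z/2$ of $x$, let
$C_x(u,w)$ be the event that $(u,z-s)\to(w,2z+s)$ inside $\Gamma_x$. Since
$\eta z/2\leq\log n$, on $F$ no path from $(u,z-s)$ can leave $\Gamma_x$
before time $2z+s$. Put $t:=z+2s$, so that $|u-w|\leq\eta t$. By
(\ref{est2}), duality and the Harris--FKG inequality, for large $n$,
\begin{equation}\label{connect}
P[C_x(u,w)]\geq\rho^2-C_0e^{-c_0t}-P[F^c]\geq\rho^2/2.
\end{equation}

Call $x$ {\em bad} if for some such $u,w$ we have $(u,z-s)\to(x,z)$ and
$(x,2z)\to(w,2z+s)$ inside $\Gamma_x$, but $C_x(u,w)$ fails. This depends
only on the marks of $\Gamma_x$. Suppose that it happens and that $F$
occurs. Then the process started from $(u,z-s)$ and the dual process
started from $(w,2z+s)$ both live for time $s$. Either the former
eventually dies, or the latter dies within time $t$, or a translate of the
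event in (\ref{est2}) occurs. Hence by (\ref{est1}) and (\ref{est2}), for
some $c_2\in(0,1)$ and all large $n$,
\begin{equation}\label{bad}
P[x\mbox{ is bad}]\leq P[F^c]+3C_0(2\log n+1)^{2d}e^{-c_0s}\leq n^{-2c_2}.
\end{equation}

Let $v(\omega)$ be the $\prec$-least element of $S^+$; any condition on
$v(\omega)$ is taken to fail if $S^+=\emptyset$. Let $\mathcal E$ be the
event in the statement. On $\mathcal E\cap F\cap F_1$ there is a site
$x\in\Phi_1(S)$ with $v(\omega)\in\Phi_3(x)$. Choose one by a fixed rule,
together with paths realizing these two connections, and let $u$ and $w$ be
the positions of the paths at times $z-s$ and $2z+s$. By $F_1$, the parts
of the paths between $u$ and $x$ and between $x$ and $w$ stay within
distance $\eta z/2$ of $x$. The event $C_x(u,w)$ fails, since
$v(\omega)\notin\Phi_3\Phi_2\Phi_1(S)$. So $x$ is bad. Let $\mathcal E_x$ be
the part of $\mathcal E\cap F\cap F_1$ on which $x$ is the chosen site.

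Let $\omega^x$ be obtained from $\omega$ by resampling the marks of
$\Gamma_x$ independently. Given $\omega\in\mathcal E_x$, by (\ref{connect})
the event $C_x(u,w)$ occurs in $\omega^x$ with probability at least
$\rho^2/2$. If it does, then $v(\omega)\in S^+(\omega^x)$, so that
$v(\omega^x)\preceq v(\omega)$. In the case of equality,
$|v(\omega^x)-x|\leq\log n$. Otherwise $v(\omega^x)\notin S^+(\omega)$, so
the paths which put this site in $S^+(\omega^x)$ must visit $\Gamma_x$. In
both cases, either $|v(\omega^x)-x|\leq7\log n$ or $\omega^x\notin F$. Now
$\omega^x$ has the same law as $\omega$, and is independent of the event
that $x$ is bad in $\omega$. Hence by (\ref{bad}),
$$
(\rho^2/2)P[\mathcal E_x]\leq
n^{-2c_2}\bigl(P[\,|v(\omega)-x|\leq7\log n]+P[F^c]\bigr).
$$
Summing over $x$ and using (\ref{Fbd}), we obtain
$$
P[\mathcal E]\leq P[F^c]+P[F_1^c]+
2\rho^{-2}n^{-2c_2}\bigl((14\log n+1)^d+1\bigr),
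$$
which is at most $n^{-c_2}$ for large $n$. \qed

Given a set $\Y$ of cells, we define an enlarged process which is allowed
to skip the middle slab of any cell of $\Y$. Put $S_0:=\{0\}$ and, for
$1\leq t\leq N$,
$$
S_t:=\begin{cases}
\Phi_t(S_{t-1})\cup\Phi_t(S_{t-2})&\mbox{if }(t-3,t]\in\Y,\\
\Phi_t(S_{t-1})&\mbox{otherwise.}
\end{cases}
$$
Clearly $\xi_{tz}\subset S_t$. On $\{\xi_{Nz}\neq\emptyset\}$, call $\Y$
{\em harmless} if $\gamma_N$ is the first minimizer of $\theta$ on $S_N$
and, for each $t$, the site $\gamma_{t-1}$ is the first $x\in S_{t-1}$ with
$\gamma_t\in\Phi_t(x)$.

\begin{lemm}\label{lemharmless}
For large $n$ and every deterministic set $\Y$ of cells,
$$
P[F,\ \xi_{Nz}\neq\emptyset,\ \Y\mbox{ is not harmless}]\leq|\Y|\,n^{-c_2}.
$$
\end{lemm}
{\em Proof.}
Suppose $S_N\neq\emptyset$. Let $\gamma_N^+$ be the first minimizer of
$\theta$ on $S_N$, and successively let $\gamma^+_{t-1}$ be the first
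$x\in S_{t-1}$ with $\gamma_t^+\in\Phi_t(x)$. If there is no such $x$, stop,
and say that the procedure is blocked at $t$. This can only happen if
$(t-3,t]\in\Y$. If the procedure is never blocked, then
$\gamma^+_t\in\xi_{tz}$ for all $t$. In that case $\gamma_t^+=\gamma_t$ by
downward induction, and $\Y$ is harmless.

Fix $t$ with $(t-3,t]\in\Y$. To each sequence $v_t,\ldots,v_N$ with
$v_i\in\Phi_i(v_{i-1})$ for $t<i\leq N$, attach the key
$(\theta(v_N),v_N,v_{N-1},\ldots,v_t)$, and compare keys lexicographically.
Order the sites $v$ according to the least key of a sequence with $v_t=v$.
Sites which begin no such sequence come last, in the order of the
enumeration. This gives a total order $\prec$ which depends only on
$\omega_{t+1},\omega_{t+2},\ldots$

Suppose that the procedure defines $\gamma_t^+$. Any sequence as above with
$v_t\in S_t$ has $v_i\in S_i$ for all $i$, so its key is no less than that
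of $\gamma_t^+,\ldots,\gamma_N^+$. Therefore $\gamma_t^+$ is the
$\prec$-least element of $S_t$, and if the procedure is blocked at $t$ then
this element is not in $\Phi_t\Phi_{t-1}\Phi_{t-2}(S_{t-3})$. On $F$, the
set $S_{t-3}$ lies within distance $n/2$ of the origin. Conditioning on the
slabs outside the cell and applying Lemma \ref{lemdelete} with $S=S_{t-3}$,
we see that the probability that $F$ occurs and the procedure is blocked at
$t$ is at most $n^{-c_2}$. \qed

Next we describe the elementary shortenings. Given sites $u$ and $v$, put
$k:=|u-v|$ and fix a shortest lattice path $u=y_0,y_1,\ldots,y_k=v$.
Consider two consecutive slabs, occupying the time interval $(0,2z]$.
Starting at time $0$, lay out $k$ consecutive {\em slots} of length
$z/(z+k)$; these lie in the first slab. Say that a mark {\em involves} a
site if it is a recovery there or an arrow to or from there. Let $\Pi(u,v)$
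be the event that
\begin{itemize}
\item for $1\leq i\leq k$, exactly three marks in the $i$th slot involve
$y_{i-1}$ or $y_i$, namely a recovery at $y_i$, then an arrow from
$y_{i-1}$ to $y_i$, then a recovery at $y_{i-1}$;
\item in the rest of $(0,2z]$, no mark involves $v$.
\end{itemize}
Call the sites named in these conditions, at the corresponding times, the
{\em tube}. The event $\Pi(u,v)$ concerns only the marks involving the
tube. By the Poisson distribution, for a constant $C_1=C_1(d,\lambda)$,
\begin{equation}\label{linkcost}
-\log P[\Pi(u,v)]\leq C_1z+C_1k\bigl(1+\log(1+k/z)\bigr).
\end{equation}

To shorten the cell $(a,a+3]$, take $u=\gamma_a$ and $v=\gamma_{a+3}$.
Discard $\omega_{a+2}$. In the pair $(\omega_{a+1},\omega_{a+3})$, resample
the marks involving the tube from their law conditioned on $\Pi(u,v)$, and
call the result $(\omega',\omega'')$. The three pairs in the cell are
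replaced by $(v,\omega'),(v,\omega'')$.

Let $\Phi',\Phi''$ be the maps associated with $\omega',\omega''$. During
the $i$th slot no path can enter or leave $\{y_{i-1},y_i\}$, and a path
which crosses the slot within this pair must start at $y_{i-1}$ and end at
$y_i$. Hence a path which crosses $\omega'$ and meets the tube runs from
$u$ to $v$. A path which avoids the tube was already present before the
resampling. Therefore
\begin{equation}\label{private}
\begin{array}{lll}
\Phi'(u)=\{v\},&\quad\Phi'(x)\subset\Phi_{a+1}(x)\setminus\{v\}
&\mbox{ for }x\neq u;\\[2pt]
\Phi''(v)=\{v\},&\quad\Phi''(x)\subset\Phi_{a+3}(x)\setminus\{v\}
&\mbox{ for }x\neq v.
\end{array}
\end{equation}

Let $F_2$ be the event that $[0,Nz]$ contains no chain of $4ed\lambda Nz$
or more arrows starting from the origin. By (\ref{chain}),
$P[F_2^c]\leq n^{-2}$ for large $n$. Given a Borel set $A\subset\R$ with
$P[T\in A]\geq n^{-1/2}$, put
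\begin{equation}\label{Bdef}
B:=\{T\in A\}\cap F\cap F_2,\qquad\mbox{so that}\quad
P[B]\geq\tfrac12P[T\in A].
\end{equation}
On $B$ the infection stays within distance $n/2$ of the origin up to time
$Nz$, so that $\xi_{Nz}\neq\emptyset$ and $T=Nz+\theta(\gamma_N)$. By
(\ref{NR}) and the choice of $D$, both (A1) and (A2) hold.

\begin{lemm}\label{lemlink}
The quantity $-\log P[\Pi(u,v)]$, evaluated at $u=\gamma_a$ and
$v=\gamma_{a+3}$, is a price for the shortening of the cell $(a,a+3]$. If
$c_1$ is small enough, depending only on $d$ and $\lambda$, then on $B$ the
average of these prices over the cells is at most $R$.
\end{lemm}
{\em Proof.}
With $t=s=a+3$, the left side of (\ref{price}) is an integral with respect
to $\Lambda$ over the set where $q_{t,t}>0$. By (A2), almost everywhere on
this set the coordinates $\gamma_{a+1},\gamma_{a+2}$ are determined by the
others. For fixed $u,v$, the resampling carries $\mu^{\otimes2}$ to its
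conditional law given $\Pi(u,v)$. Write $o$ for a generic value of
$O_{a,a}$ and $u$ for its last site (with $u=0$ if $a=0$). The left side of
(\ref{price}) is then at most
$$
\int\Lambda(do)\sum_{v\in\Z^d}\int_{\Pi(u,v)}
f\bigl(o,(v,\omega'),(v,\omega'')\bigr)\,\mu(d\omega')\mu(d\omega'')
\leq\int f\,d\Lambda .
$$

On $F$, we have $k=|\gamma_{a+3}-\gamma_a|\leq3\log n\leq3z/c_1$ for each
cell. The route lies along a single path from the origin, so on $F_2$ the
average of $k$ over the cells is at most $12ed\lambda z$. By
(\ref{linkcost}), the average price is at most
$C'c_1(1+\log(1+3/c_1))\log n$, where $C'$ depends only on $d$ and
$\lambda$. By (\ref{NR}) this is at most $R$ if $c_1$ is small enough. \qed

We now fix $c_1$, and with it $c_2$.

\begin{lemm}\label{lempreserve}
Suppose that $B$ occurs, that $\Y$ is harmless and that $\X\subset\Y$.
Write $O^{\X}=(\gamma^{\X};\omega^{\X})$. Then $\gamma^{\X}$ is the route of
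$\omega^{\X}$ with horizon $N-|\X|$, and
$T(\omega^{\X})=T(\omega)-|\X|z$.
\end{lemm}
{\em Proof.}
Consider those $t\in\{0,\ldots,N\}$ which are not of the form $a+1$ or
$a+2$ with $(a,a+3]\in\X$. For such $t$, let $S'_t$ be the set infected in
$\omega^{\X}$ at the time corresponding to $tz$. We claim that
\begin{equation}\label{sandwich}
\gamma_t\in S'_t\subset S_t .
\end{equation}
This holds for $t=0$ and is preserved across an unaltered slab. If it holds
at $a$, where $(a,a+3]\in\X$, then by (\ref{private}),
$$
\gamma_{a+3}\in S'_{a+3}\subset
\{\gamma_{a+3}\}\cup\Phi_{a+3}\Phi_{a+1}(S_a)\subset S_{a+3}.
$$
This proves (\ref{sandwich}).

Now trace the route of $\omega^{\X}$ backwards. The slabs beyond the
horizon are unchanged, and so is $\theta$. By (\ref{sandwich}) and
harmlessness, the route ends at $\gamma_N$ and steps back from $\gamma_t$
to $\gamma_{t-1}$ across each unaltered slab. Across a shortened cell,
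(\ref{private}) forces it to step back from $v$ to $v$ and then to $u$.
Hence it equals $\gamma^{\X}$.

On $F$, a path from the origin in $\omega^{\X}$ makes at most $\log n$
jumps in each slab outside the tubes, and at most $3\log n$ jumps in each
tube. By (\ref{NR}), it cannot reach $K$ by time $(N-|\X|)z$. Thus
$T(\omega^{\X})=(N-|\X|)z+\theta(\gamma_N)$, as required. \qed

\noindent{\em Proof of Theorem \ref{thharnack}.}
By (\ref{NR}) we may choose $\chi\in(0,c_2/3]$ so small that, for large
$n$, every $J\leq\chi\log_2n$ satisfies $J\leq\eps R$ and
$L^{LJ}\leq n^{c_2/3}$. Given $h\in[\log n,n^\chi]$, write $h=2^Jz$ with $J$
an integer and $z\in[c_1\log n,2c_1\log n]$. Then $0\leq J\leq\chi\log_2n$.
Use this value of $z$ in the constructions above, and define $B$ by
(\ref{Bdef}). By Lemma \ref{lemlink}, Theorem \ref{throute} applies and
provides $\X$, $\Y$ and $G$.

Since $\Y$ is independent of $\omega$, Lemma \ref{lemharmless} shows that
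for large $n$,
$$
Q[\Y\mbox{ is not harmless}]\leq\frac{L^{LJ}n^{-c_2}}{P[B]}
\leq2n^{-c_2/3}\leq\frac\eps2 .
$$
Let $f(\pi;\tilde\omega)$ be the indicator of the event that $\pi$ is the
route of $\tilde\omega$ with horizon $N-2^J$ and that
$T(\tilde\omega)+h\in A$. Each $\tilde\omega$ has exactly one route, so
$\int f\,d\Lambda=P[T+h\in A]$. By Lemma \ref{lempreserve}, we have
$f(O^{\X})=1$ when $G$ occurs and $\Y$ is harmless. Hence by parts (ii) and
(iii) of Theorem \ref{throute},
$$
\frac\eps2\leq E_Q[f(O^{\X});G]\leq\frac{P[T+h\in A]}{\eps P[B]} .
$$
Together with (\ref{Bdef}), this gives (\ref{harnack}) with
$\eps_0=\eps^2/4$. \qed

\noindent{\em Proof of Theorem \ref{thmain}.}
By adjusting $C$ we may assume that $n$ is large. Let $A=[b,b+1]$, and
suppose that $P[T\in A]\geq n^{-\chi}$. There are at least $n^\chi/3$ even
integers $h$ in $[\log n,n^\chi]$, and the corresponding events
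$\{T+h\in A\}$ are disjoint. Summing (\ref{harnack}) over these $h$ gives
$P[T\in A]\leq3\eps_0^{-1}n^{-\chi}$, which proves (\ref{smallball}).

It follows that for any $b$ and any $r>0$,
$$
P[\,|T-b|\leq r\mid\tau=\infty]\leq(2r+1)C\rho^{-1}n^{-\chi}.
$$
For large $n$ this is at most $1/2$ when $r=\rho n^\chi/(8C)$. Thus
$E[(T-b)^2\mid\tau=\infty]\geq r^2/2$ for every $b$, and (\ref{varbd})
follows. \qed

\section{Proofs for random routes}\label{secpfroute}

We return to the setting of Section \ref{secroute}. Clearly, increasing a
price gives another price. Also, if $\kappa^{(1)},\ldots,\kappa^{(p)}$ are
prices for the same shortening, then so is $\log p+\min_i\kappa^{(i)}$. We
need three further properties.

\begin{lemm}\label{lemprice}
{\rm(i)} A price at $(t,s)$ is a price at $(t',s')$ whenever $t'\geq t$ and
$s'\geq s$.

{\rm(ii)} Suppose that a shortening has a finite price at $(t,s)$. Then for
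each $j$, the $Q$-law of $O'_{t,s}$ restricted to $\{\ell=j\}$ has a density
$p_j$ with respect to $\Lambda$, and
$\log p_\ell(O'_{t,s})-\log q_{t,s}$ is a price at $(t,s)$.

{\rm(iii)} Consider shortenings of $(a_1,b_1]$ and $(a_2,b_2]$, where
$b_1\leq a_2$, with independent auxiliary variables, orders $\ell_1,\ell_2$
and prices $\kappa_1,\kappa_2$. Let $b\geq b_2$, and let $O''$ be obtained
from $O_{b,b}$ by making both replacements. Then for all $j_1,j_2$ and
$f\geq0$,
$$
E_Q\left[\frac{e^{-\kappa_1-\kappa_2}f(O'')}{q_{b,b}}\,;\
\ell_1=j_1,\ \ell_2=j_2\right]\leq\int f\,d\Lambda .
$$
\end{lemm}
{\em Proof.}
The left side of (\ref{price}) is the integral of
$e^{-\kappa}\1\{\ell=j\}f(O'_{t,s})$ over $\{q_{t,s}>0\}$, with respect to
$\Lambda$ and the law of $U$.

For (i), write $O_{t',s'}=(O_{t,s},Z)$, so that $O'_{t',s'}=(O'_{t,s},Z)$.
Up to a $\Lambda$-null set, $q_{t',s'}(o,\zeta)>0$ implies $q_{t,s}(o)>0$.
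So it suffices to apply (\ref{price}) at $(t,s)$ to the function
$\bar f:=\int f(\cdot,\zeta)\Lambda(d\zeta)$.

For (ii), taking $f$ in (\ref{price}) to be the indicator of a
$\Lambda$-null set shows that $p_j$ exists. For the proposed price, the
left side of (\ref{price}) equals
$E_Q[f(O'_{t,s})/p_j(O'_{t,s});\ell=j]$, which is at most
$\int f\,d\Lambda$.

For (iii), the second replacement alone turns $O_{b,b}$ into a word of the
form $(O_{b_1,b_1},Z)$. Fix the first auxiliary variable, so that
$\kappa_1$, $\ell_1$ and the result $o'$ of the first replacement are
functions of $o=O_{b_1,b_1}$. By (i), we may apply (\ref{price}) at $(b,b)$
for the second shortening to the function
$$
(o,\zeta)\mapsto\1\{q_{b_1,b_1}(o)>0,\ \ell_1(o)=j_1\}\,
e^{-\kappa_1(o)}f(o',\zeta).
$$
Averaging over the first auxiliary variable, we obtain the upper bound
$E_Q[e^{-\kappa_1}\bar f(O'_{b_1,b_1})/q_{b_1,b_1};\ell_1=j_1]$, with
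$\bar f$ defined as before. This is at most $\int f\,d\Lambda$ because
$\kappa_1$ is a price. \qed

Let $L\geq6$ and $N=3L^R$. For $0\leq k\leq R$, divide $(0,N]$ into
consecutive intervals of length $m_k:=3L^k$, called {\em $k$-blocks}. We
write ${\rm Av}_k$ for the average over all $k$-blocks. Put
$$
\psi_m(s):=\log q_{s-m,s},
$$
and for a $k$-block $W=(a,a+m]$, where $m=m_k$, define
$$
\Delta(W):=m^{-2}\sum_{r,s}E_Q|\psi_m(r)-\psi_m(s)|,
$$
the sum being over the integers $r,s\leq N$ in $(a-m,a+4m]$. Although
$\psi_m(s)$ may be of order $\log N$, the next lemma shows that on most
scales it varies little from place to place.

\begin{lemm}\label{lementropy}
Under {\rm(A1)} and {\rm(A2)},
$$
\sum_{k=0}^{R-1}{\rm Av}_k\,\Delta(W)\leq1000\,DR\log L .
$$
\end{lemm}
{\em Proof.}
Put $H(t,s):=-E_Q[\log q_{t,s}]$. By (\ref{qdef}), $q_{t,s}\leq N^D$. By
(A1) and (A2), given the first $s$ slabs there are at most $N^D$ sequences
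$\pi$ with positive density, so
$E_Q[1/q_{t,s}]=\Lambda\{q_{t,s}>0\}\leq N^D$. By Jensen's inequality,
\begin{equation}\label{Hrange}
|H(t,s)|\leq D\log N .
\end{equation}
If $t\leq t'$ then $q_{t',s}\leq q_{t,s}$, so that $H$ is non-decreasing in
$t$ and
$$
E_Q|\log q_{t',s}-\log q_{t,s}|=H(t',s)-H(t,s).
$$
If $s\leq s'$ and $Z:=\log q_{t,s'}-\log q_{t,s}$, then $E_Q[e^{-Z}]\leq1$.
Hence $E_Q[Z]\geq0$ and $E_Q[Z^-]\leq1$. Thus $H$ is non-increasing in $s$,
and
$$
E_Q|\log q_{t,s'}-\log q_{t,s}|\leq H(t,s)-H(t,s')+2 .
$$
Define the non-negative quantities
$$
u_m(s):=H(s-m,s)-H(s-6m,s),\qquad v_m(t):=H(t,t+m)-H(t,t+6m).
$$
For $r\leq s\leq r+5m$, comparing both $\psi_m(r)$ and $\psi_m(s)$ with
$\log q_{r-m,s}$ gives
$$
E_Q|\psi_m(r)-\psi_m(s)|\leq u_m(s)+v_m(r-m)+2 .
$$
Therefore $\Delta(W)\leq50+10m^{-1}\sum_s(u_m(s)+v_m(s-m))$, where $s$ has
the same range as in the definition of $\Delta(W)$. Each $s$ is in this
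range for at most five $k$-blocks. Hence for $k<R$,
$$
{\rm Av}_k\,\Delta(W)\leq
50+\frac{50}{N}\sum_{-N<s\leq N}\bigl(u_{m_k}(s)+v_{m_k}(s)\bigr).
$$
Since $6m_k\leq m_{k+1}$, the monotonicity of $H$ and (\ref{Hrange}) show
that $\sum_ku_{m_k}(s)$ and $\sum_kv_{m_k}(s)$ are each at most $2D\log N$.
The sum in the statement is thus at most $50R+400D\log N$, and
$\log N\leq2R\log L$. \qed

The proof of Theorem \ref{throute} uses the following dichotomy. Suppose we
shorten one of $L$ adjacent blocks, chosen at random. If the resulting word
gives away roughly which block was chosen, then less information is needed
to undo the change, and the price falls. If it does not, then the shortened
word is about as likely as a typical one, and by Lemma \ref{lementropy} the
price is bounded. So prices keep returning to a bounded range, and when
they do we can afford to double the number of cells shortened.

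\medskip
\noindent{\em Proof of Theorem \ref{throute}.}
Set
$$
\alpha:=2^{-15},\quad M:=10^{10}D\log L,\quad M':=M+10,\quad
C_2:=2M'+2\log L+10 .
$$
Choose $L$ to be a multiple of $2^{15}$, so large that
\begin{equation}\label{Lchoice}
L\geq C_2,\qquad\alpha^{-1}(7/L+e^{-M/4})\leq1/20 .
\end{equation}
Put $\eps:=\min(1/(LC_2),e^{-M'})$, and fix an integer $J\in[0,\eps R]$.

By induction on $k$, we give each $k$-block a shortening with order
$\ell\leq J$ and a finite price $\kappa\geq0$. The shortening will consist
of the elementary shortenings of a set $\X$ of $2^\ell$ cells in the block.
This set will be contained in a set $\Y$ of cells which depends only on the
auxiliary variables. Distinct $k$-blocks will have independent auxiliary
variables. For $k=0$ we use the elementary shortenings, with $\X=\Y$
consisting of the cell itself.

Suppose that this has been done for some $k<R$. Call a $k$-block
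{\em cheap} if its price is at most $M'$; this is a random event. Call the
scale $k$ {\em active} if
\begin{equation}\label{active}
{\rm Av}_k\,Q[\kappa\leq M',\ \ell<J]\geq2/L ;
\end{equation}
this is a deterministic condition. Put $m:=m_k$, and consider a
$(k+1)$-block with right endpoint $b$. It consists of $k$-blocks
$W_i=(a_i,a_i+m]$, $1\leq i\leq L$, listed from left to right, with orders
$\ell_i$ and prices $\kappa_i$. Let $w_i$ be the word obtained from
$O_{b,b}$ by shortening $W_i$. Only orders $j$ with $2^j\leq m/3$ can occur
for $W_i$.

\medskip
{\em Step 1: the new shortening.}
Let $I$ be a new auxiliary variable, uniform on $\{1,\ldots,L\}$. Say that
there is an {\em upgrade} if $k$ is active, $W_I$ is cheap, $\ell_I<J$, and
there is some $i\neq I$ with $W_i$ cheap and $\ell_i\geq\ell_I$. In that
case take the least such $i$. If $\ell_i>\ell_I$, shorten $W_i$ only, and
if $\ell_i=\ell_I$, shorten both $W_i$ and $W_I$. If there is no upgrade,
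shorten $W_I$ only. The new set $\Y$ is the union of those for
$W_1,\ldots,W_L$ if $k$ is active, and is that for $W_I$ otherwise.

The new order lies between $\ell_I$ and $J$, and exceeds $\ell_I$ when
there is an upgrade. For all but at most one of the cheap blocks among
$W_1,\ldots,W_L$, there is another cheap block of at least the same order.
By (\ref{active}), it follows that
\begin{equation}\label{orders}
{\rm Av}_{k+1}E_Q[\ell]\geq{\rm Av}_kE_Q[\ell]+L^{-1}\1\{k\mbox{ is active}\}.
\end{equation}

{\em Step 2: suspect blocks.}
For $i\leq L-4$, let $r_i$ and $s_i$ be further independent auxiliary
variables, uniform on the integers in $(a_i-m,a_i]$ and $(a_i+3m,a_i+4m]$
respectively. Given $s_i$, let $p_{i,j}$ be the densities from Lemma
\ref{lemprice}(ii) for the shortening of $W_i$ at $(s_i-m,s_i)$, and let
$\hat\kappa_i$ be the price given there. Note that
$\sum_j\int p_{i,j}\,d\Lambda=1$.

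For a word $w$, let $w[t,s]$ consist of its first $t$ sites and first $s$
slabs. Let $w\in V^{b-g}\times\Omega^{b-g}$, where $g=2^j\leq m/3$. Call an
index $i\leq L-4$ {\em suspect} for $w$ if
$$
p_{i,j}\bigl(w[s_i-m-g,s_i-g]\bigr)>
e^{M/2}\,q_{r_i-m,r_i}\bigl(w[r_i-m,r_i]\bigr).
$$
Let $\mathcal D(w)$ consist of the $\alpha L$ smallest suspect indices, or
of all of them if there are fewer. Define the event
$$
\mathcal G:=\{I\leq L-4\}\cap
\{I\in\mathcal D(w_I)\mbox{ or }\hat\kappa_I\leq M\}.
$$
With $\bar\Delta:=L^{-1}\sum_i\Delta(W_i)$, we claim that
\begin{equation}\label{Gbd}
Q[\mathcal G^c]\leq\alpha^{-1}\bigl(7/L+e^{-M/4}+6\bar\Delta/M\bigr).
\end{equation}

To see this, put $g:=2^{\ell_I}$, and suppose that $I\leq L-4$. Since
$r_I\leq a_I$, we have $w_I[r_I-m,r_I]=O_{r_I-m,r_I}$. Also
$$
\hat\kappa_I=\log p_{I,\ell_I}\bigl(w_I[s_I-m-g,s_I-g]\bigr)-\psi_m(s_I).
$$
Thus if $I$ is not suspect for $w_I$, then
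$\hat\kappa_I\leq M/2+\psi_m(r_I)-\psi_m(s_I)$. If $I$ is suspect, then
$I\in\mathcal D(w_I)$ unless $\nu\geq\alpha L$, where $\nu$ is the number of
indices $i<I$ which are suspect for $w_I$. By Markov's inequality,
\begin{equation}\label{Gbd1}
Q[\mathcal G^c]\leq\frac4L+\frac{2\bar\Delta}{M}+\frac{E_Q[\nu]}{\alpha L}.
\end{equation}

If $i\leq I-4$ then $s_i\leq a_I$, so the parts of $w_I$ used to test $i$
are the same as in the original word. For $i$ to be suspect, we must then
have either
$$
p_{i,j}(O_{s_i-m-2^j,\,s_i-2^j})>e^{M/4}q_{s_i-m-2^j,\,s_i-2^j}
\quad\mbox{for some }j,
$$
or else $\psi_m(s_i-g)-\psi_m(r_i)>M/4$. The first event has probability at
most $\sum_je^{-M/4}\int p_{i,j}\,d\Lambda=e^{-M/4}$. For the second, note
that $(r_i,s_i)$ is independent of $(\omega,g)$. Given $(\omega,g)$, the
pair $(r_i,s_i-g)$ is therefore uniform on $m^2$ of the pairs appearing in
the definition of $\Delta(W_i)$. So the second event has probability at
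most $4\Delta(W_i)/M$. Allowing for the three indices just below $I$, we
obtain
$$
E_Q[\nu]\leq3+Le^{-M/4}+4L\bar\Delta/M .
$$
Substituting this in (\ref{Gbd1}) proves (\ref{Gbd}).

\medskip
{\em Step 3: the new price.}
Define four random variables as follows, each being $+\infty$ outside the
event indicated:
$$
\begin{array}{ll}
\kappa^{(1)}:=\kappa_I&\mbox{if there is no upgrade;}\\
\kappa^{(2)}:=\kappa_I-10&\mbox{if there is no upgrade and }
I\in\mathcal D(w_I);\\
\kappa^{(3)}:=M&\mbox{if there is no upgrade, }I\leq L-4\mbox{ and }
\hat\kappa_I\leq M;\\
\kappa^{(4)}:=2M'+2\log L&\mbox{if there is an upgrade.}
\end{array}
$$
We check that each is a price for the new shortening, working conditionally
on all the $r_i$ and $s_i$. By Lemma \ref{lemprice}(i), $\kappa_i$ and
$\hat\kappa_i$ are prices at $(b,b)$ for the shortening of $W_i$. Averaging
(\ref{price}) over the value of $I$ deals with $\kappa^{(1)}$ and
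$\kappa^{(3)}$. For $\kappa^{(2)}$, the left side of (\ref{price}) is at
most
$$
\frac{e^{10}}{L}\sum_{i=1}^L
E_Q\left[\frac{e^{-\kappa_i}\1\{i\in\mathcal D(w_i)\}f(w_i)}{q_{b,b}}\,;\
\ell_i=j\right]
\leq\frac{e^{10}}{L}\int|\mathcal D(w)|f(w)\,\Lambda(dw),
$$
and this is at most $\int f\,d\Lambda$ because $e^{10}\alpha\leq1$. In an
upgrade we shorten one block or a pair of blocks, for which there are at
most $L^2$ choices. Given the choice, the orders of the chosen blocks are
determined by the new order, and their prices add up to at most $2M'$.
Parts (i) and (iii) of Lemma \ref{lemprice} now show that $\kappa^{(4)}$ is
a price.

We give the $(k+1)$-block the price
$$
\kappa:=\max\Bigl(0,\ \log4+\min_{1\leq p\leq4}\kappa^{(p)}\Bigr),
$$
which is finite. This completes the inductive construction.

If $W_I$ is cheap, then $\kappa\leq C_2-8$. If it is not, then there is no
upgrade and $\kappa_I>M+10$. In that case $\kappa\leq\kappa_I+2$, and on
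$\mathcal G$ we have $\kappa\leq\kappa_I-8$. Since $\kappa_I\geq0$, in all
cases
\begin{equation}\label{drift}
\kappa\leq\kappa_I-8+10\cdot\1_{\mathcal G^c}+C_2\1\{\kappa_I\leq M'\}.
\end{equation}

{\em Step 4: summing over scales.}
By (\ref{Gbd}), (\ref{Lchoice}) and Lemma \ref{lementropy},
$$
\sum_{k=0}^{R-1}{\rm Av}_{k+1}\,Q[\mathcal G^c]\leq
\frac R{20}+\frac{6000\,DR\log L}{\alpha M}\leq\frac R{10}.
$$
Take expectations in (\ref{drift}), average over the blocks, and sum over
$k$. Since ${\rm Av}_0E_Q[\kappa]\leq R$ and ${\rm Av}_RE_Q[\kappa]\geq0$, we
obtain
\begin{equation}\label{oftencheap}
\sum_{k=0}^{R-1}{\rm Av}_k\,Q[\kappa\leq M']\geq\frac{6R}{C_2}.
\end{equation}
Orders lie in $[0,J]$, so by (\ref{orders}) there are at most $LJ$ active
scales. Hence $|\Y|\leq L^{LJ}$ for every block. Also, by (\ref{active}),
(\ref{Lchoice}) and the bound $J\leq R/(LC_2)$,
$$
\sum_{k=0}^{R-1}{\rm Av}_k\,Q[\kappa\leq M',\ \ell<J]\leq
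LJ+\frac{2R}{L}\leq\frac{3R}{C_2}.
$$
Comparing this with (\ref{oftencheap}), we find a deterministic block for
which the event $G:=\{\kappa\leq M',\ \ell=J\}$ has $Q[G]\geq3/C_2\geq\eps$.
Take $\X$ and $\Y$ to be the sets belonging to this block. Then (i) and
(ii) hold. Finally, $\kappa$ is a price at $(N,\infty)$ by Lemma
\ref{lemprice}(i), and $q_{N,\infty}=1/P[B]$. Thus (\ref{price}) gives
$$
e^{-M'}P[B]\,E_Q[f(O^{\X});G]\leq\int f\,d\Lambda,
$$
which implies (iii). \qed

\end{document}
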